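\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{\bf Power savings in Weyl's law for almost every domain and almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the remainder in Weyl's law for typical geometries in any dimension $n\geq 2$. The improvements known so far in this setting are at best logarithmic.

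We first prove that almost every $C^r$ radial deformation of a bounded $C^2$ domain of $\R^n$ satisfies the two-term Weyl law for the Dirichlet-Laplacian with remainder $O(\lambda^{n-1-\delta})$, for an explicit $\delta>0$. We then prove that, for $r$ large, almost every $C^r$ metric on a closed manifold satisfies the pointwise Weyl law with a remainder of the same form. Its eigenfunctions therefore improve on H\"ormander's $L^\infty$ bound by a power of the frequency. In the $C^\infty$ class we obtain any prescribed subpolynomial gain.

The proofs cut the Rellich function, which moves all eigenvalues at the same relative speed, into small pieces that are moved independently. They use no information on long trajectories.
\end{abstract}

\noindent\textbf{Keywords:} Weyl's law, Rellich identity, eigenfunction bounds, prevalence.

\medskip
\noindent\textbf{AMS classification:} 35P20, 58J50, 58J37, 60E15.

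\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\Omega$ be a bounded domain of $\R^n$, $n\geq2$, and let $(\phi_j)$ be an orthonormal basis of Dirichlet eigenfunctions, with $-\Delta\phi_j=\lambda_j^2\phi_j$. We set $N_\Omega(\lambda)=\#\{j : \lambda_j\leq\lambda\}$, and we denote by $c_n$ the volume of the unit ball of $\R^n$ divided by $(2\pi)^n$. The remainder $R_\Omega$ is defined by
\begin{equation}\label{defR}
\boxed{N_\Omega(\lambda)=c_n|\Omega|\lambda^n-\tfrac14c_{n-1}\Hn(\partial\Omega)\lambda^{n-1}+R_\Omega(\lambda).}
\end{equation}
Weyl conjectured that $R_\Omega(\lambda)=o(\lambda^{n-1})$. Ivrii \cite{Ivrii} proved this for smooth domains whose periodic billiard trajectories have measure zero, a condition that holds generically \cite{PS}. This gives no rate. A power of $\lambda$ can be gained for special shapes, such as the disk \cite{KF}.

On a closed Riemannian manifold $(M,g)$ of dimension $n$, one also considers the pointwise remainder
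\begin{equation}\label{defRx}
\boxed{R_g(x,\lambda)=\sum_{\lambda_j\leq\lambda}|\phi_j(x)|^2-c_n\lambda^n.}
\end{equation}
It is $O(\lambda^{n-1})$ \cite{Ho68}, so that $\|\phi_j\|_\infty=O(\lambda_j^{(n-1)/2})$. Both bounds are sharp on the sphere. For generic metrics, $O$ becomes $o$ in the integrated remainder \cite{DG} and in the eigenfunction bound \cite{SZ}. The remainder improves by a factor $\log\lambda$ in nonpositive curvature \cite{Berard} and under more general dynamical assumptions \cite{CG1}. The best result we know for typical metrics is that of Canzani and Galkowski \cite{CG2}: for $r$ large and for a set of $C^r$ metrics that they call predominant, the integrated remainder improves by a power of $\log\lambda$.

These logarithms appear because waves can in general be followed along the classical flow only for a time of order $\log\lambda$. Much smaller remainders are expected (see, e.g., \cite{JPT}). However, the known power savings rely on additional structure: slowly expanding flows \cite{Volovoy}, Hecke symmetries \cite{IS}, or a random pseudodifferential perturbation of the operator in negative curvature \cite{IV}. This leaves two questions which, to our knowledge, were open:
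\begin{equation}\label{Pd}\tag{$\mathcal P_{\rm dom}$}
\boxed{\text{Is $R_\Omega(\lambda)=O(\lambda^{n-1-\delta})$, with $\delta>0$, for a typical domain?}}
\end{equation}
\begin{equation}\label{Pm}\tag{$\mathcal P_{\rm met}$}
\boxed{\text{Is $R_g(x,\lambda)=O(\lambda^{n-1-\delta})$, with $\delta>0$, for a typical metric?}}
\end{equation}

Our approach comes from the work of Privat, Tr\'elat and Zuazua \cite{PTZ} on an optimal design problem. They exploit the Rellich identity
\begin{equation}\label{Rellich}
\frac1{\lambda_j^2}\int_{\partial\Omega}\langle x,\nu\rangle\Big(\frac{\partial\phi_j}{\partial\nu}\Big)^2d\Hn=2\qquad\text{for every }j.
\end{equation}
By Hadamard's formula, it says that moving the boundary with normal speed $\langle x,\nu\rangle$, the \emph{Rellich function}, changes every $\log\lambda_j$ at the rate $-1$. This motion is the dilation. Because the Rellich function does not distinguish between modes, they can pass from Ces\`aro means over the spectrum, which are computable, to a sharp statement about all modes.

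We make the same passage for the counting function. Write the Rellich function as a sum of small pieces $V_b\langle x,\nu\rangle$, and give the pieces independent random amplitudes. One piece has little influence on $R_\Omega(\lambda)$, so $R_\Omega(\lambda)$ is almost independent of the amplitudes. But raising all amplitudes together amounts to changing $\lambda$. Hence $R_\Omega(\lambda)$ is almost independent of $\lambda$ over long intervals, and it is close to its Ces\`aro mean. On a manifold, the constant conformal factor plays the role of the Rellich function.

\subsection{Statement of the results}

We understand ``typical'' in the sense of prevalence \cite{HSY}.

\begin{definition}\label{defprev}
Let $\U$ be an open subset of a separable Fr\'echet space $X$. A property holds for \emph{almost every} $v\in\U$ if there exist a Borel set $\mathcal N$, containing all $v\in\U$ for which it fails, and a random element $Y$ of a compact subset of $X$, such that $\Pb(v+Y\in\mathcal N)=0$ for every $v\in X$.
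\end{definition}

Such a property holds on a dense subset of $\U$. In finite dimension, the definition reduces to that of Lebesgue. Our results also hold almost surely for a large class of Gaussian measures (Section \ref{secgauss}). Here are simplified statements.

\paragraph{Analysis of Problem \eqref{Pd}.}

\begin{maintheorem}\label{thA}
Let $r\geq2$ be an integer and let $\delta<\frac{n-1}{6(r+n-1)}$. For almost every $h\in C^r(\mathbb S^{n-1})$, the domain $\Omega=\{t\theta : \theta\in\mathbb S^{n-1},\ 0\leq t<e^{h(\theta)}\}$ satisfies $R_\Omega(\lambda)=O(\lambda^{n-1-\delta})$.
\end{maintheorem}

Theorem \ref{thdom} extends this to deformations of an arbitrary $C^2$ domain, of any topology.

\paragraph{Analysis of Problem \eqref{Pm}.}

\begin{maintheorem}\label{thB}
Let $M$ be a closed manifold of dimension $n\geq2$, let $r\geq50n$ be an integer and let $\delta<\frac{n-1}{3(r+1)}$. For almost every $C^r$ metric $g$ on $M$, one has $R_g(x,\lambda)=O(\lambda^{n-1-\delta})$ uniformly in $x$. Consequently,
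\[
N_g(\lambda)=c_n\operatorname{vol}_g(M)\lambda^n+O(\lambda^{n-1-\delta})
\quad\text{and}\quad
\|\phi_j\|_\infty=O\big(\lambda_j^{\frac{n-1-\delta}2}\big).
\]
\end{maintheorem}

Theorem \ref{thmet} gives the same conclusion inside each conformal class. Since negative curvature is an open condition, Theorem \ref{thB} applies to almost every negatively curved $C^r$ metric.

Our exponents tend to $0$ as $r\to\infty$, and we do not obtain a fixed power in the $C^\infty$ class. There we gain any prescribed \emph{subpolynomial} factor, by which we mean a nondecreasing function $\omega\geq1$ such that $\omega(\lambda)=O(\lambda^a)$ for every $a>0$. An example is $\exp((\log\lambda)^{0.99})$, which exceeds every power of $\log\lambda$.

\subsection{Structure of the article}

Section \ref{secdom} treats domains and sets up the notation used throughout. Section \ref{secmet} treats closed manifolds, where the pointwise estimate requires a second argument, based on orthogonality in the space of amplitudes. Section \ref{secfinal} discusses Gaussian measures, related methods and open questions.

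\section{Solving Problem \eqref{Pd}}\label{secdom}

\subsection{The result for general domains}

Let $\Omega$ be a bounded domain with $C^2$ boundary, and let $D$ be an open ball centered at $0$ and containing $\overline\Omega$. For $1\leq r\leq\infty$, set
\[
\U^r=\{v\in C^r(\overline D) : 1+\langle x,\nabla v\rangle>0\text{ on }\overline D\}.
\]
For $v\in\U^r$, the map $T_v(x)=e^{v(x)}x$ is increasing along rays and has Jacobian $e^{nv}(1+\langle x,\nabla v\rangle)$. It is therefore a $C^r$ diffeomorphism onto its image. We write $\Omega_v=T_v(\Omega)$. Looking at each ray shows that $\Omega_v$ depends only on $v|_{\partial\Omega}$. Moreover, $\Omega_{v+a}=e^a\Omega_v$ for $a\in\R$.

\begin{theorem}\label{thdom}
\begin{enumerate}
\item[(i)] Let $r\geq2$ be an integer and let $\delta<\frac{n-1}{6(r+n-1)}$. For almost every $v\in\U^r$, one has $R_{\Omega_v}(\lambda)=O(\lambda^{n-1-\delta})$.
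\item[(ii)] Let $\omega$ be subpolynomial. For almost every $v\in\U^\infty$, one has $R_{\Omega_v}(\lambda)=O(\lambda^{n-1}/\omega(\lambda))$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}

In the proofs, $\lambda=2^k$ is large and $w=w(\lambda)$ is a small length. We set
\[
\ell=\log\lambda,\qquad \beta=w^{(n-1)/2},\qquad I_\lambda=[\lambda/2,3\lambda].
\]
A quantity is \emph{negligible} if it is $O(\lambda^{-m})$ for every $m$. Constants may depend on the a priori bound $A$ introduced below, but never on $\lambda$ or $w$.

On $\overline D$, or on $M$ with a fixed smooth metric $g_0$, we use a smooth partition of unity $(V_b)$ such that
\begin{equation}\label{partition}
V_b\geq0,\qquad\sum_bV_b=1,\qquad\|V_b\|_{C^j}\leq C_jw^{-j}\quad(j\geq0).
\end{equation}
The supports lie in balls of radius $w$ whose centers are $w/2$-separated.

The first lemma lets us treat one dyadic range of frequencies at a time.

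\begin{lemma}\label{lemBC}
Let $X$ be a space of $C^r$ functions or sections, $r\leq\infty$. Let $Z_k$ be random elements of compact subsets of $X$, with $\sum_k\sup\|Z_k\|_{C^j}<\infty$ for every finite $j\leq r$. Let $\B_k\subset X$ be Borel sets such that
\[
\sum_k\,\sup_{v\in X}\Pb(v+Z_k\in\B_k)<\infty.
\]
Take the $Z_k$ independent and set $Y=\sum_kZ_k$. Then $Y$ takes its values in a compact set and, for every $v\in X$, almost surely $v+Y$ belongs to only finitely many $\B_k$.
\end{lemma}

\begin{proof}
Compactness follows from the uniform convergence of the series. Conditioning on all $Z_i$ with $i\neq k$ gives $\Pb(v+Y\in\B_k)\leq\sup_{v'}\Pb(v'+Z_k\in\B_k)$. We conclude with the Borel--Cantelli lemma.
\end{proof}

Next, we show that an obstacle of the size of a wavelength removes few eigenvalues. The argument is adapted from \cite{HKNSV}.

\begin{lemma}\label{lemobstacle}
Let $U$ be a bounded open set and let $K$ be a closed set of diameter at most $1/\lambda$. For $\lambda\geq\lambda_0(n)$ and $\mu\in[\lambda/4,4\lambda]$,
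\[
N_U(\mu)\leq N_{U\setminus K}\big(e^{\lambda^{-3n}}\mu\big)+C_n\ell^{2n}.
\]
\end{lemma}

\begin{proof}
After dilating by $\lambda$, the set $K$ has diameter at most $1$ and $\mu\in[1/4,4]$. For an open set $O$, let $P_O$ be the Dirichlet heat operator of $O$ at time $1$, extended by zero to $L^2(\R^n)$. Let $B$ be the ball of radius $\ell$ centered at a point of $K$. By the Feynman--Kac formula, the kernel of
\[
P_U-P_{U\setminus K}-P_{U\cap B}+P_{(U\cap B)\setminus K}
\]
is the Wiener measure of the paths that stay in $U$, meet $K$, and do not stay in $B$. It is symmetric and nonnegative. These paths have diameter at least $\ell-1$, so the integral of the kernel in either variable is at most $Ce^{-c\ell^2}$. Schur's test gives
\[
P_U\leq P_{U\setminus K}+P_{U\cap B}+Ce^{-c\ell^2}.
\]
By domain monotonicity, $P_{U\cap B}$ has at most $N_B(\ell)\leq C\ell^{2n}$ eigenvalues above $e^{-\ell^2}$. By the min-max principle, $P_{U\setminus K}$ thus has at least $N_U(\mu)-C\ell^{2n}$ eigenvalues above $e^{-\mu^2}-C'e^{-c'\ell^2}$. The last term is negligible, and the lemma follows.
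\end{proof}

We say that an open set $U\subset B(0,A)$ is \emph{$A$-regular} if, whenever $0<t\leq\rho$, the part of $\partial U$ lying in any ball of radius $\rho$ can be covered by $A(\rho/t)^{n-1}$ balls of radius $t$. We smooth the error in the one-term Weyl law very slightly, by setting
\[
E(U,\mu)=\lambda^2\int_0^{\lambda^{-2}}\Big(N_U(e^t\mu)-c_n|U|(e^t\mu)^n\Big)\,dt.
\]
The integrated form of \eqref{Rellich} is the scaling law
\begin{equation}\label{scaling}
E(e^aU,\mu)=E(U,e^a\mu).
\end{equation}

\begin{lemma}[Influence of a local modification]\label{lemlocal}
Let $U$ and $U'$ be $A$-regular sets that coincide outside a ball of radius $\rho\in[1/\lambda,1]$. Then, for $\mu\in I_\lambda$,
\[
|E(U,\mu)-E(U',\mu)|\leq C(\rho\lambda)^{n-1}\ell^{2n}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the concentric sphere of radius $2\rho$. It is a union of $J\leq C(\rho\lambda)^{n-1}$ closed sets of diameter at most $1/\lambda$. We remove them one at a time and apply Lemma \ref{lemobstacle}. For $\mu'=e^t\mu$ with $0\leq t\leq\lambda^{-2}$, this gives
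\[
N_{U\setminus S}(\mu')\leq N_U(\mu')\leq N_{U\setminus S}\big(e^{J\lambda^{-3n}}\mu'\big)+CJ\ell^{2n}.
\]
After averaging in $t$, the shift of the argument costs at most $C\lambda^2\cdot J\lambda^{-3n}\cdot\lambda^n\leq C$. Let $U_{\rm in}$ and $U_{\rm out}$ be the parts of $U$ inside and outside $S$. Then
\[
E(U,\mu)=E(U_{\rm out},\mu)+E(U_{\rm in},\mu)+O\big((\rho\lambda)^{n-1}\ell^{2n}\big).
\]
The same holds for $U'$, and $U'_{\rm out}=U_{\rm out}$.

It remains to bound $E(U_{\rm in},\mu)$, which we do by Courant's bracketing. For $t\leq8\rho$, at most $C(\rho/t)^{n-1}$ closed dyadic cubes of side $t$ meet $\partial U_{\rm in}$. Consider the maximal closed dyadic cubes contained in $U_{\rm in}$ whose side is at least $1/\lambda$. The parent of each meets $\partial U_{\rm in}$, so at most $C(\rho/t)^{n-1}$ of them have side $t$. The rest of $U_{\rm in}$ is covered by $C(\rho\lambda)^{n-1}$ further dyadic cubes of side $1/\lambda$.

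For a cube of side $t\geq1/\lambda$, the Dirichlet and Neumann counting functions are both $c_n(t\mu')^n+O((t\lambda)^{n-1})$. We use Dirichlet conditions on the maximal cubes for the lower bound, and Neumann conditions on all the cubes for the upper bound. There are $O(\ell)$ side lengths, so $|E(U_{\rm in},\mu)|\leq C(\rho\lambda)^{n-1}\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thdom}}

Assume that $1/\lambda\leq w\leq1/\ell$ and $0<\varepsilon\leq w/\ell^2$. Let $\mathcal I$ be the set of indices $b$ such that the support of $V_b$ meets $\partial\Omega$. Then $\#\mathcal I\leq C\beta^{-2}$, and $\sum_{b\in\mathcal I}V_b=1$ on $\partial\Omega$. Let $\xi=(\xi_b)_{b\in\mathcal I}$ be independent standard Gaussian variables, and let $[\xi_b]$ be the projection of $\xi_b$ onto $[-\ell,\ell]$. We set
\begin{equation}\label{Zdom}
Z=Z(\xi)=\varepsilon\sum_{b\in\mathcal I}[\xi_b]V_b,\qquad\text{so that}\qquad\|Z\|_{C^j}\leq C_j\varepsilon\ell w^{-j}.
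\end{equation}

Let $\U_A$ be the set of $v$ such that $\|v\|_{C^1}\leq A$ and $1+\langle x,\nabla v\rangle\geq1/A$. Put $\Lambda=\beta\lambda^{n-1}\ell^{2n+1}$. We denote by $\B_{\lambda,A}$ the set of $v\in\U_A$ for which the following property fails:
\begin{equation}\label{slow}
|E(\Omega_v,\mu)-E(\Omega_v,e^a\mu)|\leq3\Lambda\qquad\text{for all }\mu\in I_\lambda,\ |a|\leq\varepsilon\beta.
\end{equation}
This set is Borel, because $E(\Omega_v,\mu)$ is continuous in $v$.

\begin{proposition}\label{propdom}
For every $A$, the quantity $\sup_v\Pb(v+Z\in\B_{\lambda,A})$ is negligible.
\end{proposition}

\begin{proof}
Since $\|Z\|_{C^1}\leq C/\ell$, either the probability is zero or $v+Z(\xi)\in\U_{2A}$ for all $\xi$. In the second case, the maps $T_{v+Z}$ are uniformly bi-Lipschitz. The domains $\Omega_{v+Z}$ are thus $A'$-regular, with $A'$ depending only on $A$, $\Omega$ and $D$.

Fix $\mu\in I_\lambda$ and set $X(\xi)=E(\Omega_{v+Z(\xi)},\mu)$. Changing one variable $\xi_b$ modifies the domain only in a ball of radius $Cw$. By Lemma \ref{lemlocal}, it changes $X$ by at most $m=C(w\lambda)^{n-1}\ell^{2n}$. The bounded differences inequality \cite{McD} gives
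\[
\Pb\big(|X(\xi)-\Ex X|>\Lambda\big)\leq2\exp\Big(-\frac{2\Lambda^2}{m^2\,\#\mathcal I}\Big)\leq2e^{-c\ell^2}.
\]

Now fix $|a|\leq\varepsilon\beta$ and set $\xi'=\xi+(a/\varepsilon)(1,\dots,1)$. This translation has Euclidean length at most $C$. The law of $\xi'$ therefore has a density of bounded $L^2$ norm with respect to the law of $\xi$. By the Cauchy--Schwarz inequality, the probability that $X(\xi')$ differs from the same number $\Ex X$ by more than $\Lambda$ is also negligible.

Outside another event of negligible probability, all $\xi_b$ and $\xi_b'$ lie in $[-\ell,\ell]$. Then $Z(\xi')=Z(\xi)+a$ on $\partial\Omega$, and \eqref{scaling} gives
\[
X(\xi')=E(\Omega_{v+Z(\xi)},e^a\mu).
\]
So for each fixed pair $(\mu,a)$, the inequality in \eqref{slow} holds for $v+Z$ with $2\Lambda$ in place of $3\Lambda$, except with negligible probability.

Finally, $E$ is Lipschitz in $\log\mu$ with constant $C\lambda^{n+2}$, and $\Lambda\geq1$. A union bound over a grid of mesh $\lambda^{-n-3}$ in $(\log\mu,a)$ completes the proof.
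\end{proof}

\paragraph{Comparison with the Ces\`aro mean.}
Frank and Geisinger \cite[Theorem 1.1]{FG} proved that, for a bounded domain $U$ with $C^{1,\alpha}$ boundary, $0<\alpha\leq1$,
\[
\sum_j(\mu^2-\lambda_j^2)_+=\frac{2c_n}{n+2}|U|\mu^{n+2}-\frac{c_{n-1}}{2(n+1)}\Hn(\partial U)\mu^{n+1}+O\big(\mu^{n+1-\frac\alpha{2+\alpha}}\big).
\]
The left-hand side equals $\int_0^\mu2tN_U(t)\,dt$. For a $C^2$ domain we thus have
\begin{equation}\label{cesaro}
\int_0^\mu tR_U(t)\,dt=O(\mu^{n+2/3}).
\end{equation}
We apply this to one domain at a time, so no uniformity in $U$ is needed.

Let $v\in\U^2$ satisfy \eqref{slow}, set $U=\Omega_v$, and assume that $\varepsilon\beta\geq1/\lambda$. Since $N_U$ is nondecreasing,
\[
E(U,e^{-\lambda^{-2}}\mu)-C\lambda^{n-2}\leq N_U(\mu)-c_n|U|\mu^n\leq E(U,\mu)+C\lambda^{n-2}.
\]
Let $\mu\in[\lambda,2\lambda]$ and $t\in[\mu,e^{\varepsilon\beta/2}\mu]$. The boundary term of \eqref{defR} varies by $O(\varepsilon\beta\lambda^{n-1})$ between $\mu$ and $t$. Hence \eqref{slow} yields $|R_U(t)-R_U(\mu)|\leq C\Lambda$. We integrate this against $t\,dt$ over the interval, whose mass is comparable to $\varepsilon\beta\lambda^2$. With \eqref{cesaro}, we obtain
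\begin{equation}\label{finaldom}
|R_U(\mu)|\leq C_U\lambda^{n-1}\Big(\beta\ell^{2n+1}+\frac{\lambda^{-1/3}}{\varepsilon\beta}\Big),\qquad\mu\in[\lambda,2\lambda].
\end{equation}

\paragraph{Conclusion.}
For (i), take $w=\lambda^{-1/(3(r+n-1))}$ and $\varepsilon=w^r/\ell^3$. Then $\|Z\|_{C^r}\leq C/\ell^2$, which is summable over $\lambda=2^k$. The bracket in \eqref{finaldom} is at most $2\beta\ell^{2n+1}$, with $\beta=\lambda^{-(n-1)/(6(r+n-1))}$.

For (ii), take $w=(\omega(2\lambda)\ell^{2n+1})^{-2}$ and $\varepsilon=\lambda^{-1/6}$. Then every $C^j$ norm of $Z$ is summable, and the bracket is $O(1/\omega(2\lambda))$.

In both cases the assumptions on $w$ and $\varepsilon$ hold for large $k$, and $Z$ does not depend on $A$. By Proposition \ref{propdom} and Lemma \ref{lemBC}, the set $\mathcal N=\bigcup_{A\in\mathbb N}\limsup_k\B_{2^k,A}$ is null in the sense of Definition \ref{defprev}. For $v\notin\mathcal N$, the bound \eqref{finaldom} holds for all large $k$. This proves Theorem \ref{thdom}.

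\paragraph{Proof of Theorem \ref{thA}.}
Let $\Omega$ be the unit ball. Any $h\in C^r(\mathbb S^{n-1})$ has the extension $v(x)=\min h+\chi(|x|)(h(x/|x|)-\min h)$, where $\chi$ is smooth and nondecreasing, vanishes near $0$, and $\chi(1)=1$. It satisfies $\langle x,\nabla v\rangle\geq0$. After discarding the first terms of the series $Y$, independently of $h$, we therefore always have $v+Y\in\U^r$. The radial function of $\Omega_{v+Y}$ is $e^{h+Y}$. The set of $h$ for which the estimate fails is Borel, and $Y|_{\mathbb S^{n-1}}$ is as required in Definition \ref{defprev}.

\section{Solving Problem \eqref{Pm}}\label{secmet}

\subsection{A pointwise result}

We write metrics as $g=g_0(e^S\cdot,\cdot)$, where $S$ is a field of $g_0$-symmetric endomorphisms. This identifies the $C^r$ metrics with a vector space and gives a meaning to ``almost every metric''. The conformal change $g\mapsto e^{2v}g$ is the translation by $2v\operatorname{Id}$.

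\begin{theorem}\label{thmet}
Let $M$ be a closed manifold of dimension $n\geq2$, and set $r_0=50n$.
\begin{enumerate}
\item[(i)] Let $r\geq r_0$ be an integer and let $\delta<\frac{n-1}{3(r+1)}$. For almost every $C^r$ metric $g$, one has $\sup_x|R_g(x,\lambda)|=O(\lambda^{n-1-\delta})$.
\item[(ii)] Let $\omega$ be subpolynomial. For almost every $C^\infty$ metric $g$, one has $\sup_x|R_g(x,\lambda)|=O(\lambda^{n-1}/\omega(\lambda))$.
\end{enumerate}
Moreover, for every metric $g$ of the given regularity, the same bound holds for $e^{2v}g$ for almost every function $v$ of that regularity.
\end{theorem}

Theorem \ref{thB} follows by integrating in $x$, and by noting that $|\phi_j(x)|^2$ is at most the jump of $R_g(x,\cdot)$ at $\lambda_j$.

Bounded differences no longer suffice here, since a wave issued from $x$ may focus on a single piece. We shall instead split this wave into $w^{1-n}$ sectors. Each sector starts by spending a fixed time in its own tube. Since $\sum_bV_b=1$, a wave traveling for a time $T$ can do so in only $O(T)$ tubes. This makes the sectors almost orthogonal as functions of the random amplitudes.

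\subsection{Reduction to a return amplitude}

Let $\G_A$ be the set of metrics such that $g\geq g_0/A$ and $\|g\|_{C^{r_0}}\leq A$. Fix $\varrho\in(0,1/4)$ so small that, for all $g\in\G_{2A}$, the injectivity radius exceeds $4\varrho$ and the exponential maps are uniformly bi-Lipschitz on balls of radius $4\varrho$. Fix a smooth function $\chi$, equal to $1$ on $[0,2\varrho]$ and to $0$ on $[3\varrho,\infty)$.

Write $d=d_g(x,y)$, and let $\Theta(x,y)$ be the volume density in normal coordinates at $x$. For $\zeta=\sigma+i\eta$, with $\sigma\in I_\lambda$ and $0<\eta\leq\lambda$, we set
\[
G=(-\Delta_g-\zeta^2)^{-1},\qquad f(y)=\chi'(d)\,d^{-\frac{n-1}2}\,\Theta^{-\frac12}\,e^{i\zeta d},
\]
and we define the \emph{return amplitude}
\begin{equation}\label{defQ}
\boxed{Q_g(x,\zeta)=\int_Mf\,Gf\,d\mathrm{vol}_g.}
\end{equation}
There is no complex conjugation in \eqref{defQ}. Since $\|G\|\leq1/(2\sigma\eta)$, we have
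\begin{equation}\label{trivial}
|Q_g(x,\zeta)|\leq Ce^{-\varrho\eta}/(\lambda\eta).
\end{equation}

\begin{lemma}\label{lemtauber}
Let $g\in\G_A$ and $1/\lambda\leq\beta\leq1$. Assume that
\begin{equation}\label{goodQ}
|Q_g(x,\sigma+i\eta)|\leq\lambda^{-1}\beta\,\eta^{-3/2}\ell^3\qquad\text{for all }x\in M,\ \sigma\in I_\lambda,\ 0<\eta\leq\lambda.
\end{equation}
Then $|R_g(x,\mu)-R_g(x,\lambda)|\leq C\lambda^{n-1}\beta^{2/3}\ell^3$ for all $x\in M$ and $\mu\in[\lambda,2\lambda]$.
\end{lemma}

\begin{proof}
\emph{Step 1: the parametrix.} We use Hadamard's construction (see \cite[Section 17.4]{Ho3} and \cite{DKS}). The radial kernel of $m!(-\Delta_{\R^n}-\zeta^2)^{-1-m}$ is
\[
\Phi_m(t,\zeta)=\frac i4(2\pi)^{1-\frac n2}2^{-m}(\zeta/t)^{\frac n2-1-m}H^{(1)}_{\frac n2-1-m}(\zeta t).
\]
Let $\gamma:[0,1]\to M$ be the minimizing geodesic from $x$ to $y$. Define
\[
\alpha_0=\Theta^{-1/2},\qquad
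\alpha_m(y)=\alpha_0(y)\int_0^1t^{m-1}\big(\alpha_0^{-1}\Delta_g\alpha_{m-1}\big)(\gamma(t))\,dt.
\]
Then $\mathcal E=\sum_{m=0}^n\alpha_m\Phi_m(d,\zeta)$ satisfies $(-\Delta_g-\zeta^2)\mathcal E=\delta_x-(\Delta_g\alpha_n)\Phi_n$ for $d<4\varrho$. The formulas show that $\alpha_m$ is bounded in $C^{r_0-2-2m}$, uniformly on $\G_{2A}$, so the finite regularity of $g$ causes no difficulty.

Set $u=\chi(d)\mathcal E$ and $e=[\Delta_g,\chi(d)]\mathcal E+\chi(d)(\Delta_g\alpha_n)\Phi_n$. Then
\begin{equation}\label{green}
G\delta_x=u+Ge.
\end{equation}
For $|\zeta|t\geq1$, the asymptotics of Hankel functions give
\[
\Phi_m=e^{i\zeta t}\zeta^{\frac{n-3}2-m}t^{m-\frac{n-1}2}\big(C_{n,m}+O(|\zeta t|^{-1})\big),
\]
and the same formula for $(i\zeta)^{-1}\partial_t\Phi_m$. For $|\zeta|t\leq1$, one has $|\Phi_n|\leq C|\zeta|^{-n-2}$. It follows that $\|u\|_{L^1}\leq C\lambda^{(n-3)/2}$ and that, uniformly on $M$,
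\[
e=C_0\zeta^{\frac{n-1}2}\big(f+O(\lambda^{-1}e^{-\varrho\eta}+\lambda^{-3})\big),
\]
where $C_0$ depends only on $n$.

The function $Ge$ is continuous, by elliptic regularity. By the symmetry of the kernel of $G$ and by \eqref{green}, its value at $x$ is
\[
\mathcal R(\zeta)=\int u\,e+\int e\,Ge.
\]
In polar coordinates, the leading part of the first integral is a multiple of $\zeta^{n-2}\int\chi\chi'(t)\exp(2i\zeta t)\,dt$. One integration by parts shows that it is $O(\lambda^{n-3}e^{-\varrho\eta})$. Hence
\begin{equation}\label{Rbound}
|\mathcal R(\zeta)|\leq C\lambda^{n-1}|Q_g(x,\zeta)|+C\big(\lambda^{n-3}e^{-\varrho\eta}+\lambda^{n-5}\big)(1+\eta^{-1}).
\end{equation}

\emph{Step 2: from the resolvent to the spectral function.} Let $\eta_0=\beta^{2/3}$. The indicator function of $(\lambda,\mu]$ lies between two smooth functions $\psi$ that differ from it only within distance $\eta_0$ of the endpoints and satisfy $|\psi^{(j)}|\leq C\eta_0^{-j}$ for $j\leq2$. Let $\chi_0$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. We extend $\psi$ to the upper half-plane by
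\[
\tilde\psi(\sigma+i\eta)=\psi(\sigma)\chi_0(\eta/\lambda)+i\eta\psi'(\sigma)\chi_0(\eta/\eta_0).
\]
Direct differentiation gives $\int|\bar\partial\tilde\psi|\,d\sigma\leq C\min(1,\eta/\eta_0)$.

The Helffer--Sj\"ostrand formula reads
\[
\psi(\sqrt{-\Delta_g})\delta_x=\frac4\pi\Re\iint_{\eta>0}\bar\partial\tilde\psi(\zeta)\,\zeta\,G\delta_x\,d\sigma\,d\eta.
\]
We insert \eqref{green}. By Stokes' formula, $u$ contributes $\frac2\pi\int\psi(\sigma)\sigma\Im u|_{\zeta=\sigma}\,d\sigma$. As $t\to0$, the function $\frac2\pi\sigma\Im\Phi_m(t,\sigma)$ tends to a constant times $\sigma^{n-1-2m}$, and this constant is $nc_n$ for $m=0$. Evaluating at $y=x$, we find
\begin{multline*}
\Big|\sum_j\psi(\lambda_j)|\phi_j(x)|^2-nc_n\int\psi(\sigma)\sigma^{n-1}d\sigma\Big|\\
\leq C\lambda^{n-2}+C\lambda\int_0^\lambda\min(1,\eta/\eta_0)\sup_{\sigma\in I_\lambda}|\mathcal R(\sigma+i\eta)|\,d\eta.
\end{multline*}
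By \eqref{goodQ} and \eqref{Rbound}, the right-hand side is at most $C\lambda^{n-1}\beta\eta_0^{-1/2}\ell^3+C\lambda^{n-2}\ell$. Replacing $\psi$ by the indicator function in the integral on the left costs $C\lambda^{n-1}\eta_0$. The lemma follows from the choice of $\eta_0$.
\end{proof}

\subsection{An orthogonality lemma}

We call \emph{spectrum} of a function the support of its Fourier transform, normalized so that $s\mapsto e^{is\cdot\tau}$ has spectrum $\{\tau\}$.

\begin{lemma}\label{lemortho}
Let $(\T_\theta)$ be a finite family of subsets of a finite set $\mathcal I$, such that each $b\in\mathcal I$ belongs to at most $m$ of them. Let $F_\theta:\R^{\mathcal I}\to\mathbb C$ be continuous functions with $\sum_\theta|F_\theta|^2\leq K^2$. Assume that, for some $L,c>0$, the spectrum of each $F_\theta$ is contained in
\begin{equation}\label{spec}
\Big\{\tau\in[0,\infty)^{\mathcal I} : \sum_{b\in\mathcal I}\tau_b\leq L,\ \sum_{b\in\T_\theta}\tau_b\geq c\Big\}.
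\end{equation}
Let $s=(s_b)$ be independent variables with density $|\varphi|^2$, where $\varphi$ has its spectrum in $[-h,h]$ and $h\,\#\T_\theta\leq c/4$ for all $\theta$. Then, for every integer $p\geq1$,
\[
\Ex\Big|\sum_\theta F_\theta(s)\Big|^{2p}\leq\big(2mpLK^2/c\big)^p.
\]
\end{lemma}

\begin{proof}
For $\boldsymbol\theta=(\theta_1,\dots,\theta_p)$, set $\Psi_{\boldsymbol\theta}(s)=\prod_iF_{\theta_i}(s)\prod_b\varphi(s_b)$. The expectation equals $\|\sum_{\boldsymbol\theta}\Psi_{\boldsymbol\theta}\|_{L^2}^2$, while $\sum_{\boldsymbol\theta}\|\Psi_{\boldsymbol\theta}\|^2_{L^2}\leq K^{2p}$. By Plancherel's theorem and the Cauchy--Schwarz inequality, it suffices to show that any $\tau$ lies in the spectra of at most $(2mpL/c)^p$ of the functions $\Psi_{\boldsymbol\theta}$.

Write $l_\theta(\tau)=\sum_{b\in\T_\theta}\tau_b$ and $\Sigma(\tau)=\{\theta : l_\theta(\tau)\geq3c/4\}$. Suppose that $\tau$ lies in the spectrum of $\Psi_{\boldsymbol\theta}$. Since spectra add under multiplication, we can write $\tau=\tau'+\tau''$ with
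\[
\tau'_b\geq0,\qquad\sum_b\tau_b'\leq pL,\qquad l_{\theta_i}(\tau')\geq c\ \text{ for all }i,\qquad|\tau''_b|\leq h.
\]
Since $|l_\theta(\tau'')|\leq c/4$ for every $\theta$, all the $\theta_i$ belong to $\Sigma(\tau)$. For the same reason, $l_\theta(\tau')\geq c/2$ for every $\theta\in\Sigma(\tau)$. As $\sum_\theta l_\theta(\tau')\leq mpL$, the set $\Sigma(\tau)$ has at most $2mpL/c$ elements.
\end{proof}

\subsection{Proof of Theorem \ref{thmet}}

Fix $\gamma>0$ and $\kappa\in(0,1/100]$ such that $\gamma(r_0+1)+\kappa<1$, and assume that $\lambda^{-\gamma}\leq w\leq1/\ell$. Fix a Schwartz function $\varphi_0$ with spectrum in $[-1,1]$ and $\|\varphi_0\|_{L^2}=1$. Let $\xi_b$ be independent variables with density $|\varphi_0|^2$, one for each function $V_b$, and set
\[
s_b=\ell\xi_b/w,\qquad W_s=\sum_bs_bV_b.
\]
We define $Z=W_s/\lambda$ if $\max_b|s_b|\leq\lambda^\kappa/w$, and $Z=0$ otherwise. The second case has negligible probability. We have
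\begin{equation}\label{Zmet}
\|Z\|_{C^j}\leq C_j\lambda^{\kappa-1}w^{-j-1}.
\end{equation}
In particular $\|Z\|_{C^{r_0}}\to0$. Since $\gamma<1/(50n)$, we also have $\|Z\|_{C^3}\leq\lambda^{-9/10}$ and $\beta^2\geq\lambda^{-1/50}$ for large $\lambda$.

Let $\B_{\lambda,A}$ now be the set of $g\in\G_A$ for which \eqref{goodQ} fails. It is relatively open in $\G_A$, hence Borel.

\begin{proposition}\label{propmet}
For every $A$, the quantity $\sup_g\Pb(e^{2Z}g\in\B_{\lambda,A})$ is negligible.
\end{proposition}

\begin{proof}
Unless the probability is zero, all the metrics $e^{2tZ}g$, $0\leq t\leq1$, belong to $\G_{2A}$. By \eqref{trivial}, the bound \eqref{goodQ} is automatic when $\eta\leq\beta^2$ or $\eta\geq\ell^2$. In the remaining range, $Q$ is Lipschitz in $(x,\zeta)$ with a constant polynomial in $\lambda$. By a union bound over a grid, it suffices to fix $x$ and $\zeta$, with $\beta^2\leq\eta\leq\ell^2$, and to prove that $g'=e^{2Z}g$ satisfies
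\begin{equation}\label{aim}
|Q_{g'}(x,\zeta)|\leq C\lambda^{-1}\beta\,\eta^{-3/2}\ell^2
\end{equation}
except with negligible probability.

\medskip
\emph{Step 1: a model that is linear in $s$.} Assume that $Z=W_s/\lambda$. For $y$ in the shell $\mathcal S=\{2\varrho\leq d_g(x,y)\leq3\varrho\}$, let $t_b(y)$ be the integral of $V_b$, with respect to arclength, along the $g$-geodesic from $x$ to $y$. Write $\mathbf t(y)=(t_b(y))_b$.

The geodesic of $e^{2tZ}g$ from $x$ to $y$ is within $O(\lambda^{-9/10})$ of that of $g$ in the $C^1$ norm. The derivative of its length with respect to $t$ is the integral of $Z$ along it. Therefore
\[
d_{g'}(x,y)=d_g(x,y)+\lambda^{-1}s\cdot\mathbf t(y)+O(\lambda^{-9/5}).
\]
By the Jacobi equation, the densities $\Theta$ of $g$ and $g'$ differ by $O(\lambda^{-9/10})$. Set $a=\sigma/\lambda\in[1/2,3]$, and let $f$ be the function associated with $g$. The one associated with $g'$ is then $f_s+O(\lambda^{-4/5})$, where
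\[
f_s(y)=e^{ia\,s\cdot\mathbf t(y)}f(y).
\]

Next, with $q=e^{(n-2)Z/2}$, we have the identity
\[
-\Delta_{g'}-\zeta^2=e^{-2Z}q^{-1}\big(-\Delta_g-2\sigma^2Z-\zeta^2+\mathcal V\big)q,
\]
in which
\[
\mathcal V=q^{-1}(\Delta_gq)-\zeta^2(e^{2Z}-1)+2\sigma^2Z=O(\lambda^{1/5}).
\]
The operator $G_s=(-\Delta_g-2\sigma^2Z-\zeta^2)^{-1}$ has norm at most $1/(2\sigma\eta)$, so $\|\mathcal VG_s\|\leq\lambda^{-1/2}$. A Neumann series shows that the resolvent of $g'$ is $G_s+O(\lambda^{-3/2}/\eta)$ in operator norm.

With the self-adjoint operator $H=(-\Delta_g-\sigma^2+\eta^2)/(2\sigma)$, we have
\[
G_s=\frac i{2\sigma}\int_0^\infty e^{-\eta t}U_s(t)\,dt,\qquad U_s(t)=e^{-it(H-aW_s)}.
\]
We truncate this integral at $T=\ell^2/\eta\geq1$, with a negligible error. The volume forms of $g$ and $g'$ differ by a factor $1+O(\lambda^{-9/10})$. Altogether,
\begin{equation}\label{model}
Q_{g'}(x,\zeta)=\frac i{2\sigma\eta}\big(F(s)+O(\lambda^{-1/2})\big),
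\end{equation}
where
\[
F(s)=\int_Mf_s\,u_s\,d\mathrm{vol}_g,\qquad u_s=\eta\int_0^Te^{-\eta t}U_s(t)f_s\,dt.
\]
The function $F$ is defined for all $s$, and $\|u_s\|_{L^2}\leq C$ when $s$ is real.

\medskip
\emph{Step 2: sectors and tubes.} Partition the unit sphere of $T_xM$ into the Voronoi cells $\Gamma_\theta$ of a maximal $w$-separated set. Let $\mathcal S_\theta=\exp_x([2\varrho,3\varrho]\,\Gamma_\theta)$ and $F_\theta(s)=\int_{\mathcal S_\theta}f_su_s$, so that $F=\sum_\theta F_\theta$. The function $f$ is bounded, and the $\mathcal S_\theta$ are disjoint sets of volume at most $C\beta^2$. For real $s$, the Cauchy--Schwarz inequality thus gives
\[
\sum_\theta|F_\theta(s)|^2\leq C\beta^2.
\]

Let $\T_\theta$ be the set of indices $b$ such that the support of $V_b$ meets the tube $\exp_x([\varrho,2\varrho]\,\Gamma_\theta)$. Then $\#\T_\theta\leq C/w$, and each $b$ belongs to at most $C$ of these sets. On this tube, $\sum_{b\in\T_\theta}V_b=1$. Hence
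\begin{equation}\label{times}
t_b\geq0\ \text{ and }\ \sum_bt_b\leq3\varrho\ \text{ on }\mathcal S,\qquad\sum_{b\in\T_\theta}t_b\geq\varrho\ \text{ on }\mathcal S_\theta.
\end{equation}

\medskip
\emph{Step 3: the spectrum of $F_\theta$.} Since $W_s$ is bounded, the Dyson series shows that $U_s(t)$ is an entire function of $s$. With $\mathbf V=(V_b)_b$, the $L^2$ energy estimate gives
\[
\|U_s(t)\|\leq\exp\Big(at\max_{y\in M}\big(-\Im s\cdot\mathbf V(y)\big)\Big).
\]
Thus $F_\theta$ is entire and $|F_\theta(s)|\leq C\exp\big(\max_{\tau\in\mathcal K_\theta}(-\Im s\cdot\tau)\big)$, where $\mathcal K_\theta$ is the closed convex hull of
\[
a\big(\mathbf t(\mathcal S_\theta)+\mathbf t(\mathcal S)+[0,T]\,\mathbf V(M)\big).
\]
By the Paley--Wiener--Schwartz theorem, the spectrum of $F_\theta$ lies in $\mathcal K_\theta$. By \eqref{partition} and \eqref{times}, this set is contained in \eqref{spec}, with $L=CT$ and $c=\varrho/2$.

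\medskip
\emph{Step 4: the moment bound.} The variables $s_b$ satisfy the assumption of Lemma \ref{lemortho} with $h=w/\ell$, because $h\,\#\T_\theta\leq C/\ell$. We take $p=\lceil\ell^2\rceil$ and apply Markov's inequality. Except with probability $e^{-2p}$,
\[
|F(s)|\leq C\beta\sqrt{pT}\leq C\beta\,\eta^{-1/2}\ell^2.
\]
Together with \eqref{model}, this proves \eqref{aim}.
\end{proof}

\paragraph{Conclusion.}
For (i), we may assume that $\delta>0$. Choose $\gamma$ with $3\delta/(n-1)<\gamma<1/(r+1)$, then $\kappa$ with $\gamma(r+1)+\kappa<1$, and take $w=\lambda^{-\gamma}$. For (ii), take $w=(\omega(\lambda^4)\ell^3)^{-3}$ and any admissible $\gamma$ and $\kappa$. By \eqref{Zmet}, the relevant norms of $Z$ are summable over $\lambda=2^k$.

The law of $Z$ depends neither on $g$ nor on $A$. We may therefore apply Lemma \ref{lemBC}, either in the space of metrics or in the space of conformal factors. By Proposition \ref{propmet} and Lemma \ref{lemtauber}, almost every metric satisfies, for all large $\lambda=2^k$,
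\[
\sup_{x\in M}\ \sup_{\mu\in[\lambda,2\lambda]}|R_g(x,\mu)-R_g(x,\lambda)|\leq C\lambda^{n-1}w^{\frac{n-1}3}\ell^3.
\]
For $\mu\in[2^K,2^{K+1}]$, we sum these bounds over $k\leq K$. In case (i), the sum is $O(\mu^{n-1-\delta})$. In case (ii), the $k$-th term is at most $C2^{k(n-1)}/\omega(2^{4k})$. The terms with $k\leq K/2$ add up to $O(\mu^{(n-1)/2})$, and the others to $O(\mu^{n-1}/\omega(\mu))$. This proves Theorem \ref{thmet}.

\section{Conclusion and further comments}\label{secfinal}

\subsection{Gaussian domains and metrics}\label{secgauss}

The results are not tied to the particular series $Y$ used above. Let $Y'$ be a centered Gaussian random function of class $C^r$, with $r\geq2$ for domains and $r\geq r_0$ for metrics. Assume that $C^{r'}$ embeds continuously into its Cameron--Martin space for some integer $r'\geq r$. This is the case if that space is a Sobolev space.

Construct $Z$ with $r'$ in place of $r$, and view $\B_{\lambda,A}$ as a set of functions $v$. By Proposition \ref{propdom} or \ref{propmet} and Fubini's theorem, there is a value $z$ of $Z$ for which $\Pb(Y'+z\in\B_{\lambda,A})$ is negligible. Since $z$ is bounded in $C^{r'}$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
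\[
\Pb(Y'\in\B_{\lambda,A})\leq C\,\Pb(Y'+z\in\B_{\lambda,A})^{1/2}.
\]
By the Borel--Cantelli lemma, the metric $e^{2Y'}g$ almost surely satisfies the power saving with the exponent attached to $r'$. So does the domain $\Omega_{Y'}$, on the event $Y'\in\U^r$.

\subsection{Relationships with other averaging methods}

Besides \cite{PTZ} and \cite{HKNSV}, several ingredients have antecedents. Trading a common shift of random amplitudes for a shift of the energy is the basis of Wegner's estimate \cite{Wegner}. Combining rank inequalities with bounded differences is standard for random matrices \cite{GL}. The Paley--Wiener argument of Step 3 resembles the support theorem for the Weyl calculus \cite{Anderson}. Variation of a shape parameter was used by Hassell \cite{Hassell} to disprove quantum unique ergodicity for almost every stadium, and Li and Zworski \cite{LZ} complexify a parameter in their study of bouncing-ball modes.

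\subsection{Open questions}

\begin{itemize}
\item {\bf Smooth geometries.} In the $C^\infty$ class, only $\lambda^{o(1)}$ pieces can be moved independently by a wavelength. We do not know whether a fixed power can be gained for almost every smooth domain or metric.
\item {\bf Exponents.} We have not tried to optimize $\delta$ or the threshold $50n$, and we do not expect them to be sharp.
\item {\bf Neumann traces.} A boundary version of Theorem \ref{thmet} would give power savings for $\|\partial\phi_j/\partial\nu\|_{L^\infty(\partial\Omega)}$. The identity \eqref{Rellich} should then supply the bound on $\sum_b\tau_b$ in \eqref{spec}, but glancing rays require a separate analysis.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Anderson} R.~F.~V. Anderson. The Weyl functional calculus. \emph{J. Funct. Anal.}, 4, 1969.

\bibitem{Berard} P.~B\'erard. On the wave equation on a compact Riemannian manifold without conjugate points. \emph{Math. Z.}, 155, 1977.

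\bibitem{CG1} Y.~Canzani and J.~Galkowski. Weyl remainders: an application of geodesic beams. \emph{Invent. Math.}, 232, 2023.

\bibitem{CG2} Y.~Canzani and J.~Galkowski. Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant. arXiv:2204.11921.

\bibitem{DKS} D.~Dos Santos Ferreira, C.~Kenig, and M.~Salo. On $L^p$ resolvent estimates for Laplace--Beltrami operators on compact manifolds. \emph{Forum Math.}, 26, 2014.

\bibitem{DG} J.~J. Duistermaat and V.~Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. \emph{Invent. Math.}, 29, 1975.

\bibitem{FG} R.~L. Frank and L.~Geisinger. Two-term spectral asymptotics for the Dirichlet Laplacian on a bounded domain. In \emph{Mathematical Results in Quantum Physics}. World Scientific, 2011.

\bibitem{GL} A.~Guntuboyina and H.~Leeb. Concentration of the spectral measure of large Wishart matrices with dependent entries. \emph{Electron. Commun. Probab.}, 14, 2009.

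\bibitem{Hassell} A.~Hassell. Ergodic billiards that are not quantum unique ergodic (with an appendix by A.~Hassell and L.~Hillairet). \emph{Ann. of Math.}, 171, 2010.

\bibitem{Ho68} L.~H\"ormander. The spectral function of an elliptic operator. \emph{Acta Math.}, 121, 1968.

\bibitem{Ho3} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{HKNSV} D.~Hundertmark, R.~Killip, S.~Nakamura, P.~Stollmann, and I.~Veseli\'c. Bounds on the spectral shift function and the density of states. \emph{Comm. Math. Phys.}, 262, 2006.

\bibitem{HSY} B.~Hunt, T.~Sauer, and J.~Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.}, 27, 1992.

\bibitem{IV} M.~Ingremeau and M.~Vogel. Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature. Preprint, 2024.

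\bibitem{Ivrii} V.~Ivrii. Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary. \emph{Funct. Anal. Appl.}, 14, 1980.

\bibitem{IS} H.~Iwaniec and P.~Sarnak. $L^\infty$ norms of eigenfunctions of arithmetic surfaces. \emph{Ann. of Math.}, 141, 1995.

\bibitem{JPT} D.~Jakobson, I.~Polterovich, and J.~Toth. A lower bound for the remainder in Weyl's law on negatively curved surfaces. \emph{Int. Math. Res. Not.}, 2008.

\bibitem{KF} N.~V. Kuznetsov and B.~V. Fedosov. An asymptotic formula for eigenvalues of a circular membrane. \emph{Differ. Uravn.}, 1, 1965.

\bibitem{LZ} Z.~Li and M.~Zworski. Bouncing-ball modes in ergodic billiards. arXiv:2609.36501.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge Univ. Press, 1989.

\bibitem{PS} V.~Petkov and L.~Stojanov. On the number of periodic reflecting rays in generic domains. \emph{Ergodic Theory Dynam. Systems}, 8, 1988.

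\bibitem{PTZ} Y.~Privat, E.~Tr\'elat, and E.~Zuazua. Spectral shape optimization for the Neumann traces of the Dirichlet-Laplacian eigenfunctions. arXiv:1809.05316.

\bibitem{SZ} C.~Sogge and S.~Zelditch. Riemannian manifolds with maximal eigenfunction growth. \emph{Duke Math. J.}, 114, 2002.

\bibitem{Volovoy} A.~V. Volovoy. Improved two-term asymptotics for the eigenvalue distribution function of an elliptic operator on a compact manifold. \emph{Comm. Partial Differential Equations}, 15, 1990.

\bibitem{Wegner} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B}, 44, 1981.

\end{thebibliography}

\end{document}
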